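\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\nn}{\mathsf n}
\newcommand{\tg}{\mathsf t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Global stability over a flat boundary]{Global stability over a flat boundary for the 2D and 2D3C stratified Boussinesq equations}
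\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an inviscid, non-diffusive, linearly stratified fluid in a vertical half-plane, with Coriolis parameter $f$ and Brunt--V\"ais\"al\"a frequency $N$.
For every $0\le f<N$, we prove global regularity and scattering for small localized perturbations of the rest state that have uniform potential vorticity and extend smoothly by reflection.
This covers the resonant range $N>2f$ and, at $f=0$, the classical two-dimensional Boussinesq system, where the known lifespans for data of size $\eps$ were $\eps^{-4/3}$ and $\eps^{-2}$.
For $f>0$ the waves decay only like $t^{-1/2}$.
The proof combines a formulation by Poisson brackets in intrinsic coordinates with an energy estimate based on wave action and local smoothing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

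A stably stratified fluid responds to a localized disturbance by radiating inertia-gravity waves.
Without viscosity or diffusion, only this radiation can bring it back to rest.
In a vertical plane the effect is weak: amplitudes decay like $t^{-1/2}$, while the nonlinearity is quadratic, quasilinear and, in general, resonant.
We show that above a flat bottom, or below a rigid lid, it is nevertheless sufficient.

The model is the two-dimensional, three-component Boussinesq system
\begin{equation}\label{eq:B}\tag{2D3C}
\begin{cases}
\de_tu+U\cdot\nabla u+fe_3\times u+(\de_1p,0,\de_3p)=be_3,\\
\de_tb+U\cdot\nabla b+N^2u_3=0,\\
\nabla\cdot U=0.
\end{cases}
\end{equation}
The velocity $u=(u_1,u_2,u_3)$, the buoyancy perturbation $b$ and the pressure $p$ are functions of $t$ and $x=(x_1,x_3)$, and $U=(u_1,u_3)$, $\nabla=(\de_1,\de_3)$.
We set $\nabla^\perp=(\de_3,-\de_1)$, $\omega=\nabla^\perp\cdot U$ and $J(g,h)=\de_1g\,\de_3h-\de_3g\,\de_1h$.
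For $f=0$ and $u_2=0$, \eqref{eq:B} is the two-dimensional inviscid Boussinesq system around the buoyancy profile $N^2x_3$.

In that case, Elgindi and Widmayer \cite{EW} proved that data of size $\eps$ live for a time $\eps^{-4/3}$.
Jurja and Widmayer \cite{JW} reached $\eps^{-2}$ and asked what happens afterwards; global regularity is also listed as open in \cite{BMZ}.
With rotation, Del Zotto, Melzi and Xiang \cite{DMX} obtained the timescale $\eps^{-4/3}$ for $N\ne f$, and $\eps^{-2}$ when in addition $\frac12<N/f<2$, which excludes three-wave resonances.

We make two assumptions, both preserved by the flow. The first is that of \cite{DMX}, and the second encodes a wall at $x_3=0$:
\begin{gather}
q:=N^2f\de_1u_2+f^2\de_3b+fJ(u_2,b)=0,\label{wp}\tag{wp}\\
u_1,u_2\text{ are even and }u_3,b\text{ are odd in }x_3.\label{wall}\tag{wall}
\end{gather}

\begin{theorem}\label{thm:rot}
Let $0<f<N$ and let $s_0\ge3$ be an integer. There exist $s\in\mathbb N$ and $\eps_0,C>0$ with the following property.
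Suppose that the initial datum has finite energy, is divergence free, satisfies \eqref{wp} and \eqref{wall}, and that
\begin{equation}\label{eq:data}
\norm{\jp x^s(\omega,u_2,b)(0)}_{H^s}=\eps\le\eps_0 .
\end{equation}
Then the solution of \eqref{eq:B} is global, and for all $t\ge0$
\begin{equation}\label{eq:main}
\norm{(u,b)(t)}_{H^{s_0}}+\jp t^{\frac12}\norm{(u_1,u_2)(t)}_{W^{1,\infty}}+\jp t^{\frac{99}{100}}\norm{(u_3,b)(t)}_{W^{1,\infty}}\le C\eps .
\end{equation}
Moreover, it scatters: its $H^{s_0}$ distance to a solution of the linearized system tends to zero as $t\to\infty$.
\end{theorem}

The same is true without rotation, and then every component decays at the faster rate.

\begin{theorem}\label{thm:2D}
Let $f=0<N$, $u_2=0$, and let $s_0\ge3$ be an integer. There exist $s\in\mathbb N$ and $\eps_0,C>0$ such that every divergence-free datum of finite energy satisfying \eqref{wall} and \eqref{eq:data} generates a global solution.
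This solution scatters in $H^{s_0}$, and
\[
\norm{(U,b)(t)}_{H^{s_0}}+\jp t^{\frac{99}{100}}\norm{(U,b)(t)}_{W^{1,\infty}}\le C\eps .
\]
\end{theorem}

We know of no global stability result for these rest states in the literature.
The closest global results concern the Euler--Coriolis system \cite{GPW,RT} and the $\beta$-plane equation \cite{PW}, whose linear waves decay like $t^{-1}$.

\subsection{About the statements}

\paragraph{The wall.}
A solution satisfying \eqref{wall} restricts to a solution in $\{x_3>0\}$ with $u_3=0$ on the boundary.
Conversely, \eqref{wall} covers all half-plane data whose reflection is smooth, for instance those with $(\omega,u_2,b)(0)$ supported away from the wall.
Some compatibility of this kind is needed. Indeed, $b$ is transported along the wall, so it must vanish there in order to decay, and for $f=0$ the same then applies to $\omega$.
For data that are not compatible, and without background stratification, Chen and Hou \cite{CH} proved finite-time blow-up in the half-plane.

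We prove nothing about data on $\R^2$ without \eqref{wall}, which \cite{EW,JW,DMX} do allow.
Our regularity index $s$ is very large and has not been optimized.

\paragraph{Potential vorticity.}
Since $q$ is transported, \eqref{wp} is necessary for the decay in \eqref{eq:main}.
It is void for $f=0$. For $f>0$ it says that
\begin{equation}\label{eq:Psi}
\Psi=(x_1+f^{-1}u_2,\;x_3+N^{-2}b)
\end{equation}
preserves area. The data are therefore parametrized by a freely chosen vorticity and an area-preserving map close to the identity.

\paragraph{Parameters.}
The ratio $N/f>1$ is arbitrary, so the oceanic regime $N\gg f$ is included.
Exchanging $(x_1,u_1,fu_2,f)$ with $(x_3,u_3,b,N)$ leaves \eqref{eq:B} invariant. Hence Theorem~\ref{thm:rot} has a counterpart for $0<N<f$ with a vertical wall at $x_1=0$.
After rescaling time, Theorem~\ref{thm:2D} shows that any odd Schwartz pair $(\omega,b)(0)$, of any size, gives a global solution once $N$ is large enough.
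Strong stratification was previously known to give existence on a prescribed finite interval \cite{Tak,JK}.

\subsection{About the proofs}

The frequencies of linear waves fill the interval $[f,N]$, and only the two endpoints are responsible for the rate $t^{-1/2}$.
A wave of frequency $N$ can feed pairs of short waves of frequency $N/2$ when $N>2f$. This is the parametric subharmonic instability, established for plane waves in \cite{BMP}. Heuristically, it produces growth like $\exp(c\eps\sqrt t)$.
A wave of frequency $f$ cannot split in this way.
The wall forces the Fourier amplitude to vanish at the frequency $N$, so that only the harmless slow waves remain.
Three further ingredients turn this observation into a proof.

First, we use $\Psi$, which serves in \cite{DMX} to propagate norms of $q$, as the independent variable.
In these coordinates the system is exactly quadratic. Every nonlinear term is a bracket $J(g,h)$ with a factor that decays almost like $t^{-1}$.
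The scaling vector field, used for this problem in \cite{JW}, gains a factor $\jp x^{-1}$ in each bracket, as it does for Klainerman's null forms \cite{Kla}.
This closes the decay estimates with no analysis of resonances.
Lagrangian descriptions of this type appear in \cite{PZ,Bre}, and Lei \cite{Lei} used Lagrangian variables to expose a null structure in incompressible elasticity.

Second, up to acceptable errors, the highest derivatives of the solution satisfy
\[
\ddot\phi+\Omega^2\phi=H\phi ,
\]
where $H$ is self-adjoint, has size $\eps t^{-1/2}$ and oscillates at frequency $f$.
We estimate the wave action \cite{BG}, that is, energy divided by frequency.
Self-adjointness then cancels the difference interactions, which include all the resonant ones.
The sum interactions are non-resonant and are removed by a normal form \cite{Sha}.

Third, commuting with vector fields creates resonant terms of lower order, for which there is no cancellation.
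The slow waves concentrate near the wall, and $H$ contains the vertical group velocity as a factor.
A local smoothing estimate, in the manner of \cite{Kato,KPV}, therefore controls these terms at the cost of a small power of $t$ per vector field.

Implicit constants may depend on $N$, $f$ and $s_0$, but not on time or on the size of the solution.

\subsection{Outline of the paper}
Section~\ref{sec:lin} contains the linear estimates.
Section~\ref{sec:nonlin} reformulates the equations and reduces global existence to a bootstrap proposition.
Its pointwise part is proved in Section~\ref{sec:decay}, together with scattering, and its energy part in Section~\ref{sec:energy}.
Appendix~\ref{app} collects auxiliary facts.

\section{Linear dynamics}\label{sec:lin}

Write $\xi=(\xi_1,\xi_3)=r\nn$, where
\[
\nn=(\sn,\cs)=(\sin\theta,\cos\theta),\qquad \tg=\de_\theta\nn=(\cs,-\sn).
\]
A \emph{symbol} is a smooth function of $\theta\in\mathbb T$, which we identify with the corresponding Fourier multiplier.
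Thus $\nabla=\I|\nabla|\nn$ and $\nabla^\perp=\I|\nabla|\tg$.
The dispersion relation is the symbol
\[
\Omega=\sqrt{N^2\sn^2+f^2\cs^2}\quad\text{if }f>0,\qquad \Omega=N\sn\quad\text{if }f=0 .
\]
Its derivative is $\Omega'=(N^2-f^2)\sn\cs/\Omega$, respectively $\Omega'=N\cs$.
We say that $\fa$ \emph{divides} $\fb$ if $\fb$ is the product of $\fa$ and a symbol.
In both cases $\cs$ divides $\Omega'$, and $\Omega'$ divides $\sn\cs$.

Let $S=x\cdot\nabla-1$ and $\Gamma=(\de_1,\de_3,S)$. We write $\Gamma^{\le k}g$ for the collection of all $\Gamma^\alpha g$ with $|\alpha|\le k$.
These operators commute with symbols, and $[\de_j,S]=\de_j$.
Fix $\eta=10^{-3}$, set $\rho=\jp{x_1}\jp x^{-2}$, and define
\begin{equation}\label{eq:Theta}
\begin{aligned}
\Theta_1&=\jp t^{-\frac12}\jp{x_3}^{-\frac12},&\qquad
\Theta_2&=\Theta_1^{\frac12-2\eta}\rho^{\frac12+2\eta},\\
\Theta_3&=\jp t^{-\frac34}\jp x^{-\frac14},&
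\Theta_4&=\jp t^{-\frac12+\eta}\rho^{\frac12+\eta}.
\end{aligned}
\end{equation}
Note that
\begin{equation}\label{eq:lower}
\Theta_1,\Theta_3\ge\jp t^{-\frac34}\jp x^{-\frac12},\qquad
\Theta_2,\Theta_4\ge\jp t^{-\frac34}\jp x^{-\frac32}.
\end{equation}

\subsection{Linear dispersion}
Fix $\sigma\in\{\pm\}$. For a symbol $\fb$ and a function $h(r,\theta)$ supported in $\frac12\le r\le2$, let
\[
I[\fb,h](t,x)=\iint\e^{\I\sigma t\Omega+\I r\,x\cdot\nn}\,\fb\,h\dd r\dd\theta .
\]

\begin{lemma}\label{lem:unit}
Let $A=\norm h_{L^\infty_\theta H^4_r}$, $B=\norm h_{H^1_\theta H^4_r}$ and $G=A^{1/5}B^{4/5}$.
\begin{enumerate}
\item If $\cs$ divides $\fb$, then $|I[\fb,h]|\lesssim G\min\{\Theta_1,\Theta_2\}$.
\item If $\Omega'$ divides $\fb$, then $|I[\fb,h]|\lesssim G\min\{\Theta_3,\Theta_4\}$ and
\[
\norm{I[\fb,h](t)}_{L^\infty}\lesssim\min\big\{B\jp t^{-1},\;G\jp t^{-1}+e(t)\big\},\qquad\norm e_{L^1(0,\infty)}\lesssim G .
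\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A\lesssim B$, we have $A^{1-\vartheta}B^\vartheta\lesssim G$ for $0\le\vartheta\le\frac45$.
Let $K[h]=\int\e^{\I r\,x\cdot\nn}h\dd r$, so that $|K[h]|\lesssim\jp{x\cdot\nn}^{-3}\norm{h(\cdot,\theta)}_{H^3}$.
We use the elementary bounds
\[
\int\jp{x\cdot\nn}^{-2}\dd\theta\lesssim\jp x^{-1},\qquad
\jp x|\cs|\lesssim\jp{x_1}\jp{x\cdot\nn},\qquad
\jp x|\sn|\lesssim\jp{x_3}\jp{x\cdot\nn}.
\]
They give, for any symbol $\fa$,
\begin{equation}\label{eq:space}
|I[\cs\fa,h]|\lesssim A\rho,\qquad |I[\sn\fa,h]|\lesssim A\jp{x_3}\jp x^{-2}.
\end{equation}
They also show that the last term in $\de_\theta K[h]=K[\de_\theta h]+\I(x\cdot\tg)K[rh]$ is $O(A)$ in $L^1_\theta$.
In particular $\norm{K[h]}_{W^{1,1}_\theta}\lesssim B$.

(2) An integration by parts in $\theta$ gives
\[
t\,I[\Omega'\fa,h]=\I\sigma I[\fa,\de_\theta h]+O(A).
\]
Hence $|I[\Omega'\fa,h]|\lesssim B\jp t^{-1}$. Geometric means of this bound and \eqref{eq:space} give the bounds by $G\Theta_3$ and $G\Theta_4$.

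At unit frequency, $\e^{\I\sigma t\Omega}$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-1/2})$; see \cite[Lemma 2.2]{DMX} and, for $f=0$, \cite[Proposition 2.1]{EW}.
By the $TT^*$ argument, it maps $L^2$ to $L^4_tL^\infty_x$.
So $R(t)=\norm{I[\fa,\de_\theta h](t)}_{L^\infty}$ satisfies $\norm R_{L^4}\lesssim B$.
We take $e=\min\{A,R(t)/t\}$. Then $\int e\lesssim AT+BT^{-1/4}$ for every $T>0$, and $T=(B/A)^{4/5}$ gives $\int e\lesssim G$.

(1) Let $\zeta>0$. The set $|\sn|\le\zeta$ contributes $O(A\zeta)$ to $I[\fb,h]$.
On its complement, $\fb/\Omega'$ is a symbol divided by $\sn$, so its supremum and total variation are $O(1/\zeta)$. An integration by parts bounds this contribution by $B/(t\zeta)$.
Optimizing in $\zeta$, we find
\[
|I[\fb,h]|\lesssim(AB)^{\frac12}\jp t^{-\frac12}.
\]
Only three $r$-derivatives were used, so this also holds with $\de_rh$ in place of $h$.
Next, the identity $x_3=\cs\,(x\cdot\nn)-\sn\,(x\cdot\tg)$ gives
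\[
x_3I[\fb,h]=\I\,I[\cs\fb,\de_rh]-x\cdot I[\sn\tg\fb,h].
\]
Both $\sn$ and $\Omega'$ divide $\sn\tg\fb$. By \eqref{eq:space} and (2), the last term is $O((AB)^{1/2}\jp t^{-1/2}\jp{x_3}^{1/2})$.
This proves the bound by $G\Theta_1$. The bound by $G\Theta_2$ follows from it and \eqref{eq:space}.
\end{proof}

The factor $\cs$ required in Lemma~\ref{lem:unit} is supplied by the wall.

\begin{lemma}\label{lem:hardy}
Let $F$ be odd in $x_3$, and let $\de_3^{-1}F=\int_{-\infty}^{x_3}F$.
Then $F=\cs\,\nn\cdot\nabla\de_3^{-1}F$, and for $j\in\{0,1\}$ and $k\ge0$,
\[
\norm{\jp x^j\Gamma^{\le k}\nabla\de_3^{-1}F}_{L^2}\lesssim_k\norm{\jp x^{j+1}\jp{x_1}^{-1}\Gamma^{\le k+1}F}_{L^2}.
\]
\end{lemma}

\begin{proof}
The identity holds because $\cs\,\nn\cdot\nabla=\de_3$.
The operators $\de_1$ and $S$ preserve oddness, and $S\de_3^{-1}=\de_3^{-1}(S+1)$, while any factor $\de_3$ cancels $\de_3^{-1}$.
It therefore suffices to estimate $\de_1\de_3^{-1}F$ for $k=0$.
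By oddness, $\de_3^{-1}F=-\int_{|x_3|}^\infty F$. Also $x_1\de_1\de_3^{-1}F=\de_3^{-1}(S+2)F-x_3F$. Therefore
\[
\jp{x_1}|\de_1\de_3^{-1}F|\lesssim|x_3F|+\int_{|x_3|}^\infty|\Gamma^{\le1}F|(x_1,x_3')\dd x_3' .
\]
Since $\jp x$ increases with $|x_3|$, Hardy's inequality in $x_3$ finishes the proof.
\end{proof}

We call $\fa|\nabla|^{-1}F$ \emph{admissible} if $\fa$ is a symbol and either $F$ is odd in $x_3$ or $\cs$ divides $\fa$.
Given $m\in\mathbb N$, we set
\[
M_j(F)=\norm{\jp x^{j+1}\jp{x_1}^{-1}\Gamma^{\le m+12}F}_{L^2}\quad(j=0,1),\qquad [F]=M_0(F)^{\frac1{50}}M_1(F)^{\frac{49}{50}} .
\]
For our nonlinearity, the bound on $M_1$ will just fail to be integrable in time. The small power of $M_0$ repairs this.

\begin{proposition}\label{prop:lin}
Let $\fa|\nabla|^{-1}F$ be admissible, let $\fb$ be a symbol, let $l\in\{0,1\}$, and set
$Z(t)=\fb|\nabla|^l\e^{\I\sigma t\Omega}\fa|\nabla|^{-1}F$. Then
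\[
|\Gamma^{\le m}Z|\lesssim[F]\Theta_1,\qquad|\Gamma^{\le m}\nabla Z|\lesssim[F]\Theta_2 .
\]
If $\Omega'$ divides $\cs\fb$, then also $|\Gamma^{\le m}Z|\lesssim[F]\Theta_3$, $|\Gamma^{\le m}\nabla Z|\lesssim[F]\Theta_4$, and
\[
\norm{\Gamma^{\le m}Z(t)}_{L^\infty}\lesssim\min\big\{M_1(F)\jp t^{-1},\;[F]\jp t^{-1}+e(t)\big\},\qquad\norm e_{L^1}\lesssim[F].
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:hardy} if $F$ is odd, and then commute the vector fields onto $F$.
This reduces the claim to the case where $\cs$ divides $\fa$, $m=0$, and $M_j$ is replaced by $M_j'=\norm{\jp x^j\Gamma^{\le11}F}_{L^2}$.

Let $\sum_{\lambda\in2^{\mathbb Z}}\varphi(r/\lambda)=1$ be a dyadic partition of unity with $\varphi$ supported in $[\frac12,2]$, and let $h_\lambda=(2\pi)^{-2}\varphi(r)r^l\hat F(\lambda r\nn)$. Then
\[
Z(t,x)=\sum_\lambda\lambda^{1+l}I[\fa\fb,h_\lambda](t,\lambda x).
\]
The gradient $\nabla Z$ has the same form, with one more power of $\lambda$.
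Recall the fractional Hardy inequality \cite[Theorem 2.57]{BCD}:
\begin{equation}\label{eq:frac}
\norm{|\xi|^{-\vartheta}\hat g}_{L^2}\lesssim\norm{|x|^\vartheta g}_{L^2},\qquad0\le\vartheta<1 .
\end{equation}
We use it with $\vartheta=\frac45$. Since $r\de_r$ corresponds to $-S-3$ and $|\de_\theta\hat g|\le|\xi||\nabla\hat g|$, we get
\[
\norm{h_\lambda}_{L^2_\theta H^4_r}\lesssim\lambda^{-\frac15}\jp\lambda^{-6}(M_0')^{\frac15}(M_1')^{\frac45},\qquad
\norm{\de_\theta h_\lambda}_{L^2_\theta H^4_r}\lesssim\jp\lambda^{-7}M_1' .
\]
Moreover $A^2\lesssim\norm{h_\lambda}_{L^2_\theta H^4_r}B$. The quantities in Lemma~\ref{lem:unit} thus satisfy
\[
B\lesssim\lambda^{-\frac15}\jp\lambda^{-6}M_1',\qquad G\lesssim\lambda^{-\frac15}\jp\lambda^{-6}(M_0')^{\frac1{50}}(M_1')^{\frac{49}{50}} .
\]
For $\lambda\ge1$, the ratio $\Theta_i(t,\lambda x)/\Theta_i(t,x)$ is at most $\lambda$.
For $\lambda\le1$, it is at most $\lambda^{-1/2}$ if $i=1,3$, and at most $\lambda^{-3/2}$ if $i=2,4$.
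All the sums over $\lambda$ therefore converge.
\end{proof}

\subsection{Local smoothing}
In this subsection $f>0$. Let
\begin{equation}\label{eq:mu}
\mu=(f^2-N^2)\sn^2\cs=\Omega\,|\xi|\,\de_{\xi_3}\Omega,\qquad w=\jp{x_3}^{-\frac12-\delta},\qquad0<\delta<\tfrac18 .
\end{equation}

\begin{lemma}\label{lem:LS}
Let $\nu,\nu'$ be Fourier multipliers with $|\nu|,|\nu'|\le|\mu|$, and let $I=[t_0,t_1]$. Then
\begin{align}
\norm{w\,\nu\,\e^{\I\sigma t\Omega}h}_{L^2(\R;L^2)}&\lesssim\norm h_{H^{1/2}},\label{eq:LS1}\\
\Big\lVert w\,\nu\jp\nabla^{-1}\int_{t_0}^t\e^{\I\sigma(t-\tau)\Omega}\nu'\big(wg(\tau)\big)\dd\tau\Big\rVert_{L^2(I;L^2)}&\lesssim\log(2+|I|)\norm g_{L^2(I;L^2)} .\label{eq:LS2}
\end{align}
\end{lemma}

\begin{proof}
For fixed $\xi_1\ne0$, the map $\xi_3\mapsto\Omega$ is monotone on each half-line.
We take $\Omega$ as integration variable and apply Plancherel's theorem in $(t,x_1)$. For every $x_3$, this gives
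\[
\norm{\nu\,\e^{\I\sigma t\Omega}h}_{L^2_{t,x_1}}^2\lesssim\int\frac{\mu^2|\hat h|^2}{|\de_{\xi_3}\Omega|}\dd\xi\lesssim\int|\xi||\hat h|^2\dd\xi .
\]
Since $w\in L^2(\dd x_3)$, \eqref{eq:LS1} follows.

By \eqref{eq:LS1} and its dual, the operator in \eqref{eq:LS2} is uniformly bounded if the triangle $\{\tau<t\}\subset I^2$ is replaced by a product of intervals.
The same then holds for any union of squares whose projections on each axis are disjoint.
Repeated bisection splits the triangle into $O(\log(2+|I|))$ such unions and a subset of $\{|t-\tau|\le1\}$.
On that subset we use that all the operators involved are bounded on $L^2$.
\end{proof}

\section{Nonlinear dynamics}\label{sec:nonlin}

From now on we fix
\begin{equation}\label{eq:param}
m=6\cdot10^5s_0,\qquad n=10m,\qquad s=n+3,\qquad\beta=\frac9m,\qquad\delta=\frac\beta6,\qquad L=\frac m6 ,
\end{equation}
and write $V=(u,b)$. The following local result is proved in Appendix~\ref{app}.

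\begin{lemma}\label{lem:local}
Data as in Theorem~\ref{thm:rot} or~\ref{thm:2D} have a unique maximal solution with $\Gamma^{\le n+1}V\in C([0,T^*);L^2)$.
It satisfies \eqref{wp} and \eqref{wall}, and $T^*=\infty$ if $\norm{\nabla V}_{L^\infty}$ remains bounded.
The quantity
\[
\norm{\Gamma^{\le n}(V,\nabla p)}_{L^2}+\norm{\jp x^{\frac{19}{10}}(V,\nabla p)}_{L^\infty}
\]
is locally bounded on $[0,T^*)$ and is $O(\eps)$ at $t=0$.
\end{lemma}

We shall express the nonlinearity through the antisymmetric form
\begin{equation}\label{eq:Q}
Q(g,h)=\I|\nabla|^{-1}J(g,h)=\cs(g\,\de_1h)-\sn(g\,\de_3h).
\end{equation}
Each of the three vector fields satisfies $\Gamma Q(g,h)=Q(\Gamma g,h)+Q(g,\Gamma h)$.

\subsection{Intrinsic coordinates}
Let $f>0$. The map $\Psi$ of \eqref{eq:Psi} is transported by $U$, and $\det\nabla\Psi=1+q/(fN)^2=1$.
As long as $\norm{\nabla\Psi-\mathrm{Id}}_{L^\infty}\le\frac12$, it has an area-preserving inverse $X(t,x)=x+y(t,x)$, where $y=(y_1,y_3)$. Then
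\begin{equation}\label{eq:VX}
V\circ X=(\dot y_1,\,-fy_1,\,\dot y_3,\,-N^2y_3).
\end{equation}
The bracket $J$ is invariant under area-preserving maps. So every vector field $W$ satisfies
\begin{equation}\label{eq:curl}
(\nabla^\perp\cdot W)\circ X=\nabla^\perp\cdot(W\circ X)+\sum_{i=1,3}J(y_i,W_i\circ X).
\end{equation}
Let $P=-(\nabla p)\circ X$ and $\mathsf K=\operatorname{diag}(f^2,N^2)$.
The momentum equation, the identity $\det\nabla X=1$, and \eqref{eq:curl} with $W=\nabla p$ become, respectively,
\begin{equation}\label{eq:lag}
\ddot y+\mathsf Ky=P,\qquad\nn\cdot y=Q(y_1,y_3),\qquad\tg\cdot P=-\sum_iQ(P_i,y_i).
\end{equation}
Set $\phi=\tg\cdot y$ and $\kappa=\tg\cdot\mathsf K\nn=(f^2-N^2)\sn\cs$, so that $\mu=\sn\kappa$.
Since $\tg\cdot\mathsf K\tg=\Omega^2$, taking components along $\tg$ and $\nn$ gives
\begin{gather}
\ddot\phi+\Omega^2\phi=\cN:=-\sum_iQ(P_i,y_i)+\kappa\,Q(y_3,y_1),\label{eq:phi}\\
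\begin{aligned}
y&=\tg\phi+\nn\,Q(y_1,y_3),\\
P&=\nn\kappa\phi+\nn(\de_t^2+\nn\cdot\mathsf K\nn)Q(y_1,y_3)-\tg\sum_iQ(P_i,y_i).
\end{aligned}\label{eq:yP}
\end{gather}
We define
\[
z_\pm=\Omega^{-\frac12}(\dot\phi\pm\I\Omega\phi),\qquad\cU=\cV=(y,\dot y,P),\qquad\cF=(y_3,\dot y_3,P).
\]
Here $\norm{z_\pm}_{L^2}^2$ is the wave action, and $\cF$ lists the components that decay fast.

The change of coordinates respects the vector fields. Indeed,
\[
\Gamma(g\circ X)=(\Gamma g)\circ X+\Gamma y\cdot(\nabla g)\circ X,\qquad
\Gamma y=-\big((\nabla\Psi)^{-1}\Gamma(\Psi-x)\big)\circ X .
\]
Iterating these formulas at most $n$ times produces products in which at most one factor carries more than $n/2+1$ vector fields.
The other factors are bounded by Sobolev embedding.
Hence Lemma~\ref{lem:local} gives $\Gamma^{\le n}\cU\in C_tL^2$, with norm $O(\eps)$ at $t=0$, and weighted bounds transfer in the same way.

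\subsection{A common structure}
For $f=0$ we keep the Eulerian coordinates.
Write $U=\nabla^\perp\psi$ with $\psi$ odd in $x_3$, so that $U\cdot\nabla g=J(g,\psi)$. Define
\[
z_\pm=\psi\pm N^{-1}|\nabla|^{-1}b,\qquad\cU=\cF=(\psi,U,b),\qquad\cV=(U,b).
\]
Then \eqref{eq:B} reads
\begin{equation}\label{eq:z0}
\de_tz_\pm=\pm\I\Omega z_\pm+\cs\,Q(u_1,\psi)-\sn\,Q(u_3,\psi)\pm\I N^{-1}Q(b,\psi).
\end{equation}
In both cases, a \emph{good bracket} is a function $J(g,h)$ where $g$ is a component of $\cU$ and $h$ is a component of $\cF$.

\begin{lemma}\label{lem:struct}
Let $0\le f<N$.
\begin{enumerate}
\item The function $(\de_t-\I\sigma\Omega)z_\sigma$ is a finite sum of admissible terms $\fa|\nabla|^{-1}F$ in which $F$ is a good bracket.
\item The datum $z_\sigma(0)$ is a finite sum of admissible terms with $M_1(F)\lesssim\eps$.
\item Every component of $\cU$ is a finite sum of terms $\fb|\nabla|^lz_\sigma$ with $l\in\{0,1\}$, and of terms $\fa|\nabla|^{-1}F$ with $F$ a good bracket.
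For components of $\cF$, $\Omega'$ divides $\cs\fb$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use \eqref{eq:phi} and \eqref{eq:z0}. The brackets $J(P_i,y_i)$, $J(u_3,\psi)$ and $J(b,\psi)$ are odd, and the other terms carry a factor $\cs$.

For (3) with $f>0$, use \eqref{eq:yP} and the time derivative of its first line, substituting $\ddot y=P-\mathsf Ky$ in the quadratic terms. The linear parts of $y_3$, $\dot y_3$ and $P$ contain the factor $\sn$.
For $f=0$, (3) follows from the definition of $z_\pm$ and from $\Omega'=N\cs$.

For (2) with $f>0$, we have $\phi=-\I|\nabla|^{-1}\nabla^\perp\cdot y$, and likewise for $\dot\phi$.
By \eqref{eq:curl}, $\nabla^\perp\cdot\dot y=\omega\circ X-\sum_iJ(y_i,\dot y_i)$.
Both curls are odd. At $t=0$ they inherit the localization of $\omega$ and of $y=-(u_2/f,b/N^2)\circ X$.
For $f=0$, we have $\psi=-\I\cs|\nabla|^{-1}\de_3^{-1}\omega$, and Hardy's inequality gives $\norm{\jp x^{s-1}\de_3^{-1}\omega(0)}_{H^s}\lesssim\eps$. The function $b(0)$ is odd and localized.
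\end{proof}

\subsection{Bootstrap argument}

\begin{proposition}\label{prop:boot}
Let $\eps\le\eps_1\ll1$ and $T_0<T^*$. Suppose that on $[0,T_0]$ the above variables are defined and satisfy
\begin{gather}
\norm{\Gamma^{\le k}\cV(t)}_{L^2}\le\cE_k(t):=\eps_1\jp t^{(k+1)\beta},\qquad0\le k\le n,\label{eq:B1}\\
\begin{aligned}
|\Gamma^{\le m}\cU|&\le\eps_1\Theta_1,&\qquad|\Gamma^{\le m}\nabla\cU|&\le\eps_1\Theta_2,\\
|\Gamma^{\le m}\cF|&\le\eps_1\Theta_3,&|\Gamma^{\le m}\nabla\cF|&\le\eps_1\Theta_4 .
\end{aligned}\label{eq:B2}
\end{gather}
Then \eqref{eq:B1} and \eqref{eq:B2} hold with $\eps_1$ replaced by $C(\eps+\eps_1^{3/2})$, where $C$ depends only on $N$, $f$ and $s_0$.
\end{proposition}

The proof occupies Sections~\ref{sec:decay} and~\ref{sec:energy}.

\begin{proof}[Proof of Theorems~\ref{thm:rot} and~\ref{thm:2D}]
Lemmas~\ref{lem:local} and~\ref{lem:interp} give $|\Gamma^{\le m+1}\cV|\lesssim\jp x^{-5/3}$ locally uniformly in time, with constant $O(\eps)$ at $t=0$.
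For $f=0$, integrating $\nabla\psi$ along circles starting from the wall then gives $|\Gamma^{\le m}\psi|\lesssim\jp x^{-2/3}$.
By \eqref{eq:lower}, the quotients of the two sides in \eqref{eq:B2} tend to zero as $|x|\to\infty$, locally uniformly in time.
So the best constant in \eqref{eq:B1}--\eqref{eq:B2} is continuous in $T_0$, and it is $O(\eps)$ initially.

Moreover, \eqref{eq:B2} implies $\norm{\nabla V}_{L^\infty}\lesssim\eps_1$. This keeps $\Psi$ invertible and allows the solution to be continued.
Take $\eps_1=C_1\eps$, with $C_1$ large and then $\eps_0$ small.
Proposition~\ref{prop:boot} and continuity give $T^*=\infty$, and \eqref{eq:B1}--\eqref{eq:B2} hold for all times.
The decay rates follow from \eqref{eq:VX}, \eqref{eq:B2} and Lemma~\ref{lem:decay}.
The $H^{s_0}$ bound and scattering are proved in Section~\ref{sec:scat}.
\end{proof}

\section{Bootstrap for the pointwise bounds}\label{sec:decay}

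We work under the assumptions of Proposition~\ref{prop:boot}.

\subsection{Decay}

\begin{lemma}\label{lem:bracket}
Every good bracket $F$ satisfies
\begin{align}
|\Gamma^{\le m+12}F|&\lesssim\eps_1^2\jp t^{-1+2\eta}\rho\,\jp x^{-\frac\eta2}\jp{x_1}^{-\frac12}\jp{x_3}^{-\frac12},\label{eq:J1}\\
|\Gamma^{\le m+12}F|&\lesssim\eps_1^2\jp t^{-\frac54+\eta}\jp x^{-\frac54+\eta}\jp{x_3}^{-\frac12}.\label{eq:J2}
\end{align}
Consequently $M_1(F)\lesssim\eps_1^2\jp t^{-1+2\eta}$, $M_0(F)\lesssim\eps_1^2\jp t^{-5/4+\eta}$ and $[F]\lesssim\eps_1^2\jp t^{-1-\eta}$.
\end{lemma}

\begin{proof}
Since $(n+1)\beta\le91$, \eqref{eq:B1} and Sobolev embedding give $|\Gamma^{\le n-2}\cU|\lesssim\eps_1\jp t^{91}\jp x$. The factor $\jp x$ is needed only for $\psi$.
Apply Lemma~\ref{lem:interp} to the functions in \eqref{eq:B2}, with $j=13$ and $k=n-m-3$.
Since $1300/k\le\eta/4$, it shows that \eqref{eq:B2} holds with $m+13$ vector fields, up to a factor $C(\jp t\jp x)^{\eta/4}$.

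With $R=x_1\de_3-x_3\de_1$, we have the identity
\[
|x|^2J(g,h)=(x\cdot\nabla g)\,Rh-Rg\,(x\cdot\nabla h).
\]
Hence $\jp x|J(g,h)|\lesssim|\Gamma^{\le1}g||\nabla h|+|\nabla g||\Gamma^{\le1}h|$.
Also, $\Gamma^\alpha J(g,h)$ is a linear combination of the brackets $J(\Gamma^{\alpha'}g,\Gamma^{\alpha''}h)$ with $|\alpha'|+|\alpha''|\le|\alpha|$. Therefore
\[
|\Gamma^{\le m+12}F|\lesssim\eps_1^2(\jp t\jp x)^{\frac\eta2}\jp x^{-1}\min\{\Theta_1\Theta_4+\Theta_2\Theta_3,\;\Theta_1\Theta_3\}.
\]
The second entry of the minimum gives \eqref{eq:J2}.
For the first, we use $\rho\le\jp x^{-1}\le\jp{x_3}^{-1}$ to get
\[
\Theta_1\Theta_4+\Theta_2\Theta_3\lesssim\jp t^{-1+\eta}\rho^{\frac12}\jp x^{-\eta}\jp{x_3}^{-\frac12}.
\]
Since $\jp x^{-1}=\rho^{1/2}\jp{x_1}^{-1/2}$, this gives \eqref{eq:J1}.

The weight in $M_1$ is $\rho^{-1}$, so \eqref{eq:J1} bounds $M_1$. Similarly, \eqref{eq:J2} bounds $M_0$.
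The resulting exponent for $[F]$ is at most $-1-\frac1{200}+2\eta\le-1-\eta$.
\end{proof}

\begin{lemma}\label{lem:decay}
The bounds \eqref{eq:B2} hold with $C(\eps+\eps_1^2)$ in place of $\eps_1$. Moreover, the quantity
\[
D(t):=\eps_1\jp t^{-1}+\norm{\Gamma^{\le m}\cF(t)}_{L^\infty}
\]
satisfies $D(t)\lesssim\eps_1\jp t^{-99/100}$ and
\begin{equation}\label{eq:D}
\int_0^tD(\tau)\jp\tau^\gamma\dd\tau\lesssim_\gamma\eps_1\jp t^\gamma\qquad\text{for every }\gamma>0 .
\end{equation}
\end{lemma}

\begin{proof}
We estimate the two kinds of terms in Lemma~\ref{lem:struct}(3).

In a term $\fb|\nabla|^lz_\sigma$, we insert Duhamel's formula. By Lemma~\ref{lem:struct}(1)--(2), Proposition~\ref{prop:lin} applies to the datum and to the source at each time $\tau$.
For $0\le\vartheta\le1$ we have
\[
\int_0^t\jp{t-\tau}^{-\vartheta}\jp\tau^{-1-\eta}\dd\tau\lesssim\jp t^{-\vartheta}.
\]
By Lemma~\ref{lem:bracket}, these terms therefore satisfy \eqref{eq:B2} with constant $C(\eps+\eps_1^2)$.
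The last estimate of Proposition~\ref{prop:lin} bounds their contribution to $D$ in two ways.
Using $M_1$, it is $O(\eps_1\jp t^{-1+3\eta})$.
Using $[F]$, it is $O(\eps_1\jp t^{-1})$ plus a function with $L^1_t$ norm $O(\eps_1)$, which gives \eqref{eq:D}.

For a term $Y=\fa|\nabla|^{-1}F$, note that the right side of \eqref{eq:J1} is at most $\eps_1^2\jp t^{-3/4}\jp x^{-3/2-\eta/2}$.
Lemma~\ref{lem:CZ} gives
\[
\jp x^{\frac12}|\Gamma^{\le m}Y|+\jp x^{\frac32}|\Gamma^{\le m}\nabla Y|\lesssim\eps_1^2\jp t^{-\frac34},
\]
which suffices by \eqref{eq:lower}.
Using \eqref{eq:J2} instead, the same lemma gives $\norm{\Gamma^{\le m}Y}_{L^\infty}\lesssim\eps_1^2\jp t^{-6/5}$, which bounds the contribution to $D$.
\end{proof}

\subsection{Scattering}\label{sec:scat}
Assume now that \eqref{eq:B1}--\eqref{eq:B2} hold for all times, with $\eps_1\sim\eps$.
Let $\e^{t\mathcal L}$ be the linearized flow, which is uniformly bounded on every $H^k$, and let $W(t)=\e^{-t\mathcal L}V(t)$. We claim that
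\begin{equation}\label{eq:cauchy}
\norm{W(t)-W(T)}_{L^2}\lesssim\eps T^{-\frac1{20}},\qquad1\le T\le t\le2T .
\end{equation}
For $f=0$, the components of $U\cdot\nabla V$ are good brackets, so the claim follows from the bound on $M_0$.

For $f>0$, we split frequencies at $\lambda=T^{-3/5}$.
Conservation of energy gives $|\widehat{U\cdot\nabla V}|\lesssim\eps^2|\xi|$. The frequencies $|\xi|\le\lambda$ thus contribute $O(\eps^2T\lambda^2)$.
Next, $\norm{V\circ X-V}_{L^2}$ and the $L^2$ norms of the quadratic terms in $y$ and $\dot y$ are bounded by $C\norm\cU_{L^\infty}\norm{\cU}_{H^1}$. So \eqref{eq:VX} and \eqref{eq:yP} give
\[
V=\sum_\sigma\fb_\sigma z_\sigma+O_{L^2}(\eps T^{-\frac12+2\beta}),
\]
where the vector-valued symbols $\fb_\sigma$ satisfy $\mathcal L\fb_\sigma=\I\sigma\Omega\fb_\sigma$.
By \eqref{eq:J2} and \eqref{eq:frac} with $\vartheta=\frac7{10}$, the part of $(\de_t-\I\sigma\Omega)z_\sigma$ with $|\xi|>\lambda$ has $L^2$ norm $O(\eps^2\lambda^{-3/10}T^{-5/4+\eta})$.
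Integrating in time proves \eqref{eq:cauchy}.

Finally, \eqref{eq:B1} and \eqref{eq:B2} give $\norm{W(t)}_{H^{2s_0}}\lesssim\eps\jp t^{(2s_0+1)\beta}\le\eps\jp t^{1/40}$.
Interpolating with \eqref{eq:cauchy} and summing over dyadic $T$, we see that $W(t)$ is $O(\eps)$ in $H^{s_0}$ and converges in that space.

\section{Bootstrap for the energy}\label{sec:energy}

It remains to improve \eqref{eq:B1}. Fix $k\le n$ and $|\alpha|\le k$.
Products in which both factors carry many vector fields are negligible, because
\begin{equation}\label{eq:mid}
\norm{\Gamma^{\le l}\cV}_{L^\infty}\lesssim\eps_1\jp t^{l\beta-3},\qquad\frac m3\le l\le\frac n2+1 .
\end{equation}
For $l\le m$, this follows from \eqref{eq:B2}, since $m\beta=9$.
For $l=m+j$, apply Lemma~\ref{lem:interp} to $\Gamma^{\le m}\cV$, using $\norm{\Gamma^{\le n-2}\cV}_{L^\infty}\lesssim\cE_n$.
Since $j\le4m+1$, the resulting power of $\jp t$ is
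\[
\beta j\,\frac{10m+1}{9m-3}\le\beta\Big(j+\frac{2m}3\Big)=l\beta-3 .
\]

We call a function an \emph{error} if its $L^2$ norm is $O(D\cE_k)$.
By \eqref{eq:D}, an error contributes $O(\eps_1\cE_k^2)$ to the time integral of an energy identity of order $k$.

\subsection{The case $f=0$}
Apply $\Gamma^\alpha$ to \eqref{eq:B} and test with $(\Gamma^\alpha U,N^{-2}\Gamma^\alpha b)$.
The linear terms, the pressure and the transport term $U\cdot\nabla\Gamma^\alpha\cV$ drop out.
The remaining terms are bounded by $|\Gamma^{\le l}\cV||\Gamma^{\le k+1-l}\cV|$ with $1\le l\le\frac{k+1}2$.
They are errors, by the definition of $D$ if $l\le m$ and by \eqref{eq:mid} otherwise.
Hence $\norm{\Gamma^{\le k}\cV}_{L^2}^2\lesssim\eps^2+\eps_1\cE_k^2$.
Together with Lemma~\ref{lem:decay}, this proves Proposition~\ref{prop:boot} for $f=0$.

\subsection{The principal part for $f>0$}
By \eqref{eq:Q}, $\norm{Q(g,h)}_{L^2}\lesssim\norm g_{L^2}\norm{\nabla h}_{L^\infty}$, and the roles of $g$ and $h$ may be exchanged.
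We always place the factor with fewer vector fields in $L^\infty$. Then \eqref{eq:B1}, \eqref{eq:B2} and \eqref{eq:mid} give
\begin{equation}\label{eq:quad}
\norm{\Gamma^{\le k}Q(g,h)}_{L^2}\lesssim\eps_1\jp t^{-\frac12}\cE_k
\end{equation}
for all components $g,h$ of $\cU$. Let $z_\sigma^\alpha=\Gamma^\alpha z_\sigma$.
By \eqref{eq:yP} and \eqref{eq:quad}, it suffices to prove
\begin{equation}\label{eq:goal}
\norm{z_\sigma^\alpha(t)}_{L^2}^2\lesssim\eps^2+\eps_1\cE_k(t)^2 .
\end{equation}

For a function $a$, acting by multiplication, define the operator
\[
H(a)=\tfrac12\,\Omega^{-\frac12}(\sn\,a\,\mu+\mu\,a\,\sn)\,\Omega^{-\frac12}.
\]
It is self-adjoint when $a$ is real, and its norm on $L^2$ is $O(\norm a_{L^\infty})$.

\begin{lemma}\label{lem:princ}
Let $a^{\alpha'}=\de_3\Gamma^{\alpha'}y_1$. Up to an error,
\begin{equation}\label{eq:princ}
(\de_t-\I\sigma\Omega)z_\sigma^\alpha=-\I\sum_{\sigma'=\pm}\ \sum_{\alpha'}\sigma'\binom\alpha{\alpha'}H(a^{\alpha'})\,z_{\sigma'}^{\alpha-\alpha'},
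\end{equation}
where the sum runs over $\alpha'\le\alpha$ with $|\alpha'|\le|\alpha|/2$ and $|\alpha'|<m/3$.
\end{lemma}

\begin{proof}
The left side equals $\Omega^{-1/2}\Gamma^\alpha\cN$. Expand it by the Leibniz rule.
A term in which both factors carry at least $m/3$ vector fields is an error, by \eqref{eq:mid}.
So is any other term whose factor with fewer vector fields comes from $\cF$.
With $\alpha''=\alpha-\alpha'$, what remains of $\Gamma^\alpha\cN$ is
\[
\sum_{\alpha'}\binom\alpha{\alpha'}\Big(-Q(\Gamma^{\alpha''}P_1,\Gamma^{\alpha'}y_1)+\kappa\,Q(\Gamma^{\alpha''}y_3,\Gamma^{\alpha'}y_1)\Big).
\]
Since $\de_1y_1=-\de_3y_3-J(y_1,y_3)$, we have $\norm{\de_1\Gamma^{\alpha'}y_1}_{L^\infty}\lesssim D$.
By \eqref{eq:Q}, the expression in parentheses is therefore, up to an error,
\[
\sn\big(a^{\alpha'}\Gamma^{\alpha''}P_1\big)-\mu\big(a^{\alpha'}\Gamma^{\alpha''}y_3\big).
\]
By \eqref{eq:yP}, $P_1=\mu\phi$ and $y_3=-\sn\phi$ up to quadratic terms.
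These produce errors, by \eqref{eq:quad} and $\norm{a^{\alpha'}}_{L^\infty}\lesssim\eps_1\jp t^{-1/2}$.
It remains to substitute $\phi=\frac1{2\I}\Omega^{-1/2}(z_+-z_-)$.
\end{proof}

The coefficients in \eqref{eq:princ} oscillate at frequency $f$ and concentrate near the wall.
To see this, write $a=a^{\alpha'}$ as $a_++a_-$, where $a_\iota=\frac12(a-\I\iota f^{-1}\dot a)$.
By \eqref{eq:lag}, $\ddot a+f^2a=\de_3\Gamma^{\alpha'}P_1$. Thus
\begin{equation}\label{eq:a}
\norm{a_\iota}_{L^\infty}\lesssim\eps_1\jp t^{-\frac12},\qquad\norm{(\de_t-\I\iota f)a_\iota}_{L^\infty}\lesssim D .
\end{equation}
Since $m/3+L+2\le m$ and $\Theta_2\le\jp{x_3}^{-3/4}$, \eqref{eq:B2} also gives
\[
|\nabla^{\le L+1}a_\iota|\lesssim\eps_1\Theta_1^{1-4\delta}\Theta_2^{4\delta}\le\eps_1\jp t^{-\frac12+2\delta}w .
\]
For $T\ge1$, call an interval $I\subset[0,T_0]$ \emph{$T$-short} if $T\le\jp t\le2T$ on $I$ and $|I|\le T^{1-8\delta}$. On such an interval,
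\begin{equation}\label{eq:aw}
\norm{w^{-1}\nabla^{\le L+1}a_\iota}_{L^2(I;L^\infty)}\lesssim\eps_1T^{-2\delta}.
\end{equation}

\begin{lemma}\label{lem:NLS}
If $I$ is $T$-short and $|\nu|\le|\mu|$, then
\[
\norm{w\,\nu\jp\nabla^{-L}z_\sigma^\alpha}_{L^2(I;L^2)}\lesssim\cE_k(T),\qquad|\alpha|\le k\le n .
\]
\end{lemma}

\begin{proof}
Let $\Lambda_j$ be the supremum of $\norm{w\,\nu\jp\nabla^{-j}z_\sigma^\alpha}_{L^2(I;L^2)}$ over all such $\nu$, $\sigma$ and $|\alpha|\le k$.
By \eqref{eq:B1}, $\Lambda_0\lesssim T^{1/2}\cE_k(T)$.

Let $1\le j\le L$, and apply Duhamel's formula to \eqref{eq:princ} from the left endpoint of $I$.
By \eqref{eq:D}, $\int_ID\lesssim\eps_1$. So \eqref{eq:LS1} bounds the contributions of the initial value and of the error by $C\cE_k(T)$.
Write $z'=\Omega^{-1/2}z_{\sigma'}^{\alpha-\alpha'}$. There are two more kinds of terms.

The terms containing $\mu(a\,\sn z')$ are estimated by \eqref{eq:LS2} and \eqref{eq:aw}. They contribute at most $CT^{-2\delta}\log(2+T)\,\cE_k(T)$.

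For the terms containing $\sn(a\,\mu z')$, we use the equivalence $\norm{wg}_{H^{-l}}\sim\norm{w\jp\nabla^{-l}g}_{L^2}$.
It holds for every weight with $|\de^\gamma w|\lesssim_\gamma w$ and $w(x)\lesssim\jp{x-x'}w(x')$; see \cite[Section 4.2.2]{ET}.
With \eqref{eq:aw}, it gives
\[
\norm{a\,\mu z'}_{L^1(I;H^{1-j})}\lesssim\norm{a/w}_{L^2(I;W^{j,\infty})}\norm{w\,\mu z'}_{L^2(I;H^{1-j})}\lesssim T^{-2\delta}\Lambda_{j-1}.
\]
By \eqref{eq:LS1} and Minkowski's inequality, this bounds their contribution.

Altogether, $\Lambda_j\lesssim\cE_k(T)+T^{-2\delta}\Lambda_{j-1}$. We iterate $L$ times and use $2\delta L=\frac12$.
\end{proof}

\subsection{Wave action and normal form}

\begin{proof}[Proof of Proposition~\ref{prop:boot} for $f>0$]
In view of Lemma~\ref{lem:decay}, only \eqref{eq:goal} remains to be shown.
By Lemma~\ref{lem:princ}, $\frac{\mathrm d}{\mathrm dt}\norm{z_\sigma^\alpha}_{L^2}^2$ equals $O(D\cE_k^2)$ plus a linear combination of the terms
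\[
\operatorname{Im}\,(H(a)z',z)_{L^2},\qquad a=a^{\alpha'},\quad z'=z_{\sigma'}^{\alpha-\alpha'},\quad z=z_\sigma^\alpha .
\]
The term with $\alpha'=0$ and $\sigma'=\sigma$ vanishes, because then $z'=z$ and $H(a)$ is self-adjoint.
In every other term we split $a=a_++a_-$ and introduce the phase
\[
\Phi(\xi,\xi')=\iota f+\sigma'\Omega(\xi')-\sigma\Omega(\xi),
\]
where $\xi'$ and $\xi$ are the frequencies of $z'$ and $z$.

For a function $g(\Phi)=\int\tilde g(\tau)\e^{\I\tau\Phi}\dd\tau$ with $\tilde g\in L^1(\R)$, let
\begin{equation}\label{eq:T}
\cT_g(a_\iota,z',z)=\int_\R\tilde g(\tau)\,\e^{\I\iota f\tau}\big(H(a_\iota)\e^{\I\sigma'\tau\Omega}z',\,\e^{\I\sigma\tau\Omega}z\big)_{L^2}\dd\tau .
\end{equation}
This is the trilinear form $(H(a_\iota)z',z)_{L^2}$ with the additional multiplier $g(\Phi)$, and
\[
|\cT_g|\lesssim\norm{a_\iota}_{L^\infty}\norm{z'}_{L^2}\norm z_{L^2}.
\]
Such representations are used in \cite{DIPP}, and a variant with the Laplace transform is used in \cite{DMX}.

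Take $\chi\in C_c^\infty(-\frac f2,\frac f2)$ equal to $1$ near $0$, and let $g(\Phi)=(1-\chi(\Phi))/(\I\Phi)$.
Both functions lie in $H^1(\R)$, so their Fourier transforms are integrable.
Since $1=\chi+\I\Phi g$,
\[
(H(a_\iota)z',z)_{L^2}=\cT_\chi+\frac{\mathrm d}{\mathrm dt}\cT_g-\mathcal R .
\]
Here $\mathcal R$ is the sum of the three forms $\cT_g$ in which one argument is replaced by $(\de_t-\I\iota f)a_\iota$, $(\de_t-\I\sigma'\Omega)z'$ or $(\de_t-\I\sigma\Omega)z$, respectively.
By \eqref{eq:a} and \eqref{eq:quad}, $|\cT_g|\lesssim\eps_1\cE_k^2$ and $|\mathcal R|\lesssim D\cE_k^2$. Both are acceptable in \eqref{eq:goal}.

We turn to the resonant part $\cT_\chi$.
If $\sigma'=-\sigma$, then $|\Phi|\ge2\min\Omega-f=f$, and $\cT_\chi=0$. This is where we use $f<N$.

We may therefore assume $\sigma'=\sigma$ and $\alpha'\ne0$, so that $z'$ carries at most $k-1$ vector fields.
On the support of $\chi(\Phi)$,
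\[
\frac f2\le|\Omega(\xi)-\Omega(\xi')|\lesssim\frac{|\xi-\xi'|}{\max\{|\xi|,|\xi'|\}} .
\]
Let $a_\iota=\sum_{\lambda\ge1}a_{\iota,\lambda}$ be an inhomogeneous Littlewood--Paley decomposition.
By the last inequality, we may insert a smooth cutoff $\Pi_\lambda$ to frequencies $O(\lambda)$ on both $z$ and $z'$ in $\cT_\chi(a_{\iota,\lambda},z',z)$.
Since $w(x)\lesssim\jp{x-x'}w(x')$, convolution estimates give
\[
\norm{w^{-1}a_{\iota,\lambda}}_{L^\infty}\lesssim\lambda^{-L-1}\norm{w^{-1}\nabla^{\le L+1}a_\iota}_{L^\infty},\qquad
\norm{w\,\Pi_\lambda h}_{L^2}\lesssim\lambda^L\norm{w\jp\nabla^{-L}h}_{L^2}.
\]
In each of the two terms of $H$, the symbol $\mu$ acts on either $z$ or $z'$.
On a $T$-short interval, we estimate that factor by Lemma~\ref{lem:NLS}, with $\nu$ a constant multiple of $\mu\,\Omega^{-1/2}\e^{\I\sigma\tau\Omega}$. The bound is uniform in $\tau$.
We estimate the other factor by \eqref{eq:B1}, and the coefficient by \eqref{eq:aw}. Summing over $\lambda$ gives
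\[
\int_I|\cT_\chi|\dd t\lesssim\eps_1T^{-2\delta}\cE_{k-1}(T)\cE_k(T)\lesssim\eps_1T^{-8\delta}\cE_k(T)^2,
\]
because $\beta=6\delta$.
The set $\{T\le\jp t\le2T\}$ is covered by $O(T^{8\delta})$ $T$-short intervals.
Summing over these, and then over dyadic $T\le\jp t$, we obtain $\int_0^t|\cT_\chi|\lesssim\eps_1\cE_k(t)^2$.
This proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{Auxiliary estimates}\label{app}

Call a positive weight $\Theta$ \emph{temperate} if $\Theta(x'+\e^\tau x)\sim\Theta(x)$ for $|x'|,|\tau|\le1$.
The weights in \eqref{eq:Theta} are temperate, uniformly in $t$.

\begin{lemma}\label{lem:interp}
Let $\Theta\lesssim M$ be temperate. If $|g|\le\Theta$ and $|\Gamma^{\le k}g|\le M$, then $|\Gamma^{\le j}g|\lesssim\Theta^{1-j/k}M^{j/k}$ for $0\le j\le k$.
\end{lemma}

\begin{proof}
Fix $x$ and consider $G(x',\tau)=g(x'+\e^\tau x)$ on the unit ball of $\R^3$.
Then $\norm G_{C^0}\lesssim\Theta(x)$ and $\norm G_{C^k}\lesssim M(x)$.
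The derivatives of $G$ of order at most $j$ at the origin control $\Gamma^{\le j}g(x)$.
Now use $\norm G_{C^j}\lesssim\norm G_{C^0}^{1-j/k}\norm G_{C^k}^{j/k}$.
\end{proof}

\begin{lemma}\label{lem:CZ}
Let $\fa$ be a symbol, and let $|F|+|\nabla F|\le\jp x^{-\gamma}$ with $1<\gamma<2$. Then
\[
\big|\fa|\nabla|^{-1}F\big|\lesssim\jp x^{1-\gamma},\qquad|\fa F|\lesssim\jp x^{-\gamma}\log(2+|x|).
\]
\end{lemma}

\begin{proof}
The kernel of $\fa|\nabla|^{-1}$ is $O(|x|^{-1})$, which gives the first bound.
Up to a multiple of the identity, $\fa$ is a principal value convolution with a kernel that is $O(|x|^{-2})$ and has mean zero on circles.
The region $|x-x'|\le\frac12$ contributes $O(\jp x^{-\gamma})$, by this cancellation.
The region $\frac12\le|x-x'|\le\frac12\jp x$ produces the logarithm.
The rest is bounded by $C\int(\jp x+|x'|)^{-2}|x'|^{-\gamma}\dd x'\lesssim\jp x^{-\gamma}$.
\end{proof}

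\begin{proof}[Proof of Lemma~\ref{lem:local}]
The field $U(0)$ is the Leray projection of $(\de_3^{-1}\omega(0),0)$.
Since $\omega(0)$ is odd, Hardy's inequality gives $\norm{\jp x^{s-1}\de_3^{-1}\omega(0)}_{H^s}\lesssim\eps$.
Hence $\norm{\Gamma^{\le n+1}V(0)}_{L^2}\lesssim\eps$.

Existence, uniqueness and the continuation criterion in $H^{n+1}$ follow from the classical energy method; see \cite[Chapter 3]{MB} and \cite[Proposition 3.1]{DMX}.
Uniqueness preserves \eqref{wall}, and the transport of $q$ preserves \eqref{wp}.
The operator $S$ generates the scaling symmetry of \eqref{eq:B}.
So $S^jV$ solves the equation linearized at $V$, with sources $S^iU\cdot\nabla S^{j-i}V$ for $0<i<j$.
The linear energy estimate then propagates $S^jV\in C_tH^{n+1-j}$, by induction on $j$.
The gradient $\nabla p$ is obtained by applying symbols to $V$ and $U\cdot\nabla U$, so $\Gamma^{\le n}\nabla p\in C_tL^2$.

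For the spatial decay, let $v=\min\{\jp x,R\}^{1.95}$ with $R\ge1$.
The weights $v^{100}$ belong to the Muckenhoupt class $A_{100}$, uniformly in $R$.
Symbols are therefore uniformly bounded for the norm $\norm{v\,\cdot}_{L^{100}}$; see \cite[Chapter V]{Ste}.
Since $|\nabla v|\lesssim v$, this gives $\norm{vV(0)}_{L^{100}}\lesssim\eps$ and
\[
\norm{v\nabla p}_{L^{100}}+\Big|\frac{\mathrm d}{\mathrm dt}\norm{vV}_{L^{100}}\Big|\lesssim(1+\norm V_{W^{1,\infty}})\norm{vV}_{L^{100}} .
\]
We apply Gr\"onwall's lemma and let $R\to\infty$.
Finally, a function $g$ satisfies $|g|\ge\frac12|g(x)|$ on the ball of radius $|g(x)|/(2\norm g_{W^{1,\infty}})$ around $x$. Hence
\[
\jp x^{1.95\cdot\frac{100}{102}}|g(x)|\lesssim\norm{\jp\cdot^{1.95}g}_{L^{100}}+\norm g_{W^{1,\infty}} .
\]
The exponent on the left exceeds $\frac{19}{10}$, and we take $g=(V,\nabla p)$.
\end{proof}

\end{document}
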